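\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\spl}{\mathrm{sp}}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Integral points and monodromy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral points of a smooth affine variety are not Zariski dense, provided that no component of a normal crossing boundary carries an open subgroup of the \'etale fundamental group. The exceptional set is independent of the number field and of the set of bad primes. We deduce the finiteness predicted by Lang and Vojta for every smooth affine variety with a proper period map, and more generally whenever a semisimple local system or a variation of Hodge structure detects all degenerations. No condition is placed on the monodromy group or on the Hodge numbers, and the local system need not come from geometry. The proof applies the Subspace Theorem on \'etale covers in which a boundary divisor breaks into many disjoint pieces, using a dimension estimate which is uniform in the cover.
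\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Siegel's theorem can be read as a statement about fundamental groups. A smooth affine curve has finitely many $S$-integral points, over every number field and for every $S$, exactly when the loop around each puncture generates a subgroup of infinite index. In higher dimensions, Lang and Vojta conjecture that integral points are not Zariski dense on varieties of log general type.

A large fundamental group is one of the main sources of such varieties. A variety with a generically finite period map is of log general type \cite{Zuo}, and so is a variety with a big Zariski dense representation in a semisimple group \cite{CDY}. In particular, a variety with a quasi-finite period map should have finitely many integral points. This case of the Lang--Vojta conjecture, which is a general form of the Shafarevich conjecture, is singled out by Javanpeykar and Litt \cite{JLi}.

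Outside the cases governed by abelian varieties, little is known about it. Lawrence and Venkatesh \cite{LV} prove non-density for local systems of geometric origin with very large monodromy whose Hodge numbers satisfy certain inequalities. To pass from non-density to finiteness one needs such hypotheses on every subvariety, and this has been achieved for families of subvarieties of abelian varieties \cite{LS}, \cite{KM}. For a general geometric period map, or a general variety with large \'etale fundamental group, Ellenberg--Lawrence--Venkatesh \cite{ELV} and Brunebarbe--Maculan \cite{BM} show that the number of integral points of height at most $B$ is $O(B^{\epsilon})$.

In this paper we show that the criterion in Siegel's theorem remains sufficient for non-density in every dimension, once the loop around a puncture is replaced by the fundamental group of a punctured neighbourhood of a boundary divisor. The criterion is weak enough to be checked on all subvarieties at once, and so it also gives finiteness.

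\subsection{Non-density results}
Let $X$ be a quasi-projective variety over $\Qbar$. We call $\Sigma\subset X(\Qbar)$ an \textit{integral set} if $\Sigma\subset\mathcal{X}(\OO_{K,S})$ for some number field $K$, some finite set of places $S$, and some separated finite type model $\mathcal{X}$ of $X$ over $\OO_{K,S}$. We say $X$ is \textit{Mordellic} if all its integral sets are finite.

Suppose $X$ is smooth. A \textit{good compactification} of $X$ is a smooth projective variety $\overline{X}$ containing $X$ as the complement of a strict normal crossing divisor. Given a component $E$ of this divisor, let $E^\circ$ be the complement in $E$ of the other components, and let $T$ be a tubular neighbourhood of $E^\circ$ in $X\cup E^\circ$. We write $\Gamma_E$ for the image of $\pi_1(T-E^\circ)$ in $\Gamma:=\pi_1(X(\CC))$, and $\gamma_E\in\Gamma_E$ for the class of a small loop around $E$. The pair $(\Gamma_E,\gamma_E)$ is well defined up to conjugation.

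\begin{definition}
The divisor $E$ is \textit{split} if the closure of $\Gamma_E$ in the profinite completion $\widehat{\Gamma}=\pi_1^{\textup{\'et}}(X)$ has infinite index.
\end{definition}

\begin{theorem}\label{thm:nondense}
Let $X$ be a smooth quasi-projective variety over $\Qbar$ of dimension $n>0$, let $\overline{X}$ be a good compactification, and let $D^{\spl}$ be the union of the split boundary components. Suppose there are $n$ algebraically independent regular functions on $\overline{X}-D^{\spl}$. Then there is a proper closed subset $Z\subset X$ such that every integral set has only finitely many points outside $Z$.

In particular, this holds if $X$ is affine and every boundary component is split.
\end{theorem}

Often it suffices to look at the loops $\gamma_E$.

\begin{corollary}\label{cor:loops}
Let $X$ be smooth and affine of positive dimension, with a good compactification $\overline{X}$. The conclusion of Theorem \ref{thm:nondense} holds in each of the following cases.
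\begin{enumerate}
\item There is a representation $\rho:\Gamma\to\GL_N(\CC)$, whose image has Zariski closure $G$, such that no $\rho(\gamma_E)$ centralises the identity component $G^\circ$.
\item The group $\Gamma$ has a residually finite quotient in which every $\gamma_E$ has infinitely many conjugates.
\end{enumerate}
\end{corollary}

For instance, if $G$ is connected with trivial centre, condition (1) says only that $\rho$ ramifies along each boundary component.

\subsection{Finiteness results}
By a \textit{degeneration} in $X$ we mean a morphism $\phi:C-\{c\}\to X_{\CC}$ which does not extend over $c$, where $c$ is a point of a smooth complex curve $C$. Let $\VV$ be a polarisable integral variation of Hodge structure on $X(\CC)$. If $\phi^*\VV$ has trivial monodromy around $c$, then it extends to a variation of Hodge structure on $C$.

\begin{definition}
We say $\VV$ \textit{detects degenerations} if, for every degeneration with trivial monodromy around $c$, there is a flat rational tensor near $c$ which is a Hodge tensor at $c$ but not on any neighbourhood of $c$.
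\end{definition}

This is a criterion of N\'eron--Ogg--Shafarevich type: a curve can only leave $X$ if its monodromy is infinite or its Mumford--Tate group drops.

\begin{theorem}\label{thm:finite}
Let $X$ be a smooth quasi-affine variety over $\Qbar$. Then $X$ is Mordellic in each of the following cases.
\begin{enumerate}
\item There is a semisimple complex local system on $X(\CC)$ whose local monodromy is non-diagonalisable for every degeneration.
\item There is a polarisable integral variation of Hodge structure on $X(\CC)$ which detects degenerations.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:proper}
A smooth quasi-affine variety over $\Qbar$ is Mordellic if it carries a polarised integral variation of Hodge structure with proper period map.
\end{corollary}

For families of varieties, the hypothesis of part (2) can be checked on the singular fibres. This gives the following Shafarevich-type statement, in which monodromy does not appear.

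\begin{corollary}\label{cor:families}
Let $B$ be a smooth projective variety over $\Qbar$, and let $f:\mathcal{Y}\to B$ be a flat projective morphism with fibres of pure dimension $d\geq 1$. Suppose that every singular fibre $Y$ over $B(\CC)$ has only isolated Du Bois hypersurface singularities, and that $\omega_Y$ is generated by global sections at one or more of them. If the locus $X\subset B$ of smooth fibres is quasi-affine, then it is Mordellic.
\end{corollary}

Nodes are Du Bois in every dimension, and so are all rational singularities. Examples are given in section \ref{subsec:examples}.

\subsection{Approximation results}
The theorems above rest on an analogue of the strong form of Siegel's theorem. Here $h$ denotes the height attached to an ample line bundle, and $m_S$ the proximity function at a finite set of places (see section \ref{subsec:review}).

\begin{theorem}\label{thm:approx}
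Suppose that either
\begin{enumerate}
\item $X$ is smooth and $W$ is a split boundary component of a good compactification, or
\item $X$ is normal and projective, and $W\subsetneq X$ is a nonempty connected closed subscheme such that $\pi_1^{\textup{\'et}}(W)$ has image of infinite index in $\pi_1^{\textup{\'et}}(X)$.
\end{enumerate}
Then for every $\epsilon>0$ there is a proper closed subset $Z\subset X$ with the following property. For every number field $K$ over which the data are defined, every finite set $S$ of places of $K$, and every integral set $\Sigma\subset X(K)$,
\[
m_S(x,W)\leq\epsilon\, h(x)+O(1)\qquad\text{for all }x\in\Sigma-Z.
\]
\end{theorem}

In case (2) one may take $\Sigma=X(K)$. When $W$ is a point, case (2) is essentially due to McKinnon and Roth \cite{MR}, who use Seshadri constants on \'etale covers. When $X$ is an abelian variety, Faltings \cite{Fal91} proves such an inequality with no condition on $W$.

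\subsection{Relation to the Shafarevich conjecture}
Corollary \ref{cor:proper} settles the number field form of the conjecture in \cite{JLi} for smooth quasi-affine varieties with proper period map. We do not prove that conjecture in general, for two reasons. Firstly, we need regular functions in order to bound the height by the proximity to the boundary, so we obtain no finiteness for projective varieties or for $\mathcal{A}_g$ with $g>1$. Secondly, we have no control near a boundary divisor which is not split. For example, smooth plane quartics specialise to hyperelliptic curves with the same Mumford--Tate group, so $H^1$ does not detect degenerations of quartics. For this reason Theorem \ref{thm:finite} does not give the Shafarevich conjecture for all hypersurfaces \cite{JLo}, although their moduli spaces are affine.

\subsection{Comparison with the work of Corvaja--Zannier, Levin and Ru--Vojta}
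Corvaja and Zannier \cite{CZ02} prove Siegel's theorem by passing to an \'etale cover with at least three punctures, and applying the Subspace Theorem to bases of functions adapted to each puncture. Our argument follows this plan. Their method has been extended to higher dimensions in \cite{CZ04}, \cite{Levin}, \cite{Aut} and \cite{RV}, where the boundary is required to satisfy numerical conditions, typically that it has many big components. Particular \'etale covers are used to produce such components by Faltings \cite{Fal02} and Zannier \cite{Zan}, for complements of branch curves.

The components which appear in our covers are pairwise disjoint, and so in dimension greater than one they are never big. We need no positivity from them. What we use instead is Lemma \ref{lem:count}: vanishing along one of $r$ conjugate components imposes a proportion $O(1/r)$ of all conditions, with a constant computed on the base. Given this estimate, the inequality of Proposition \ref{prop:cover} could also be deduced from the main theorem of Ru and Vojta \cite{RV}. We argue directly, which shows that the exceptional set is independent of $K$ and $S$. Towers of \'etale covers are also the main tool in \cite{ELV} and \cite{BM}, where they are combined with the determinant method.

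\subsection{Notation}
We fix an embedding $\Qbar\subset\CC$. Varieties are irreducible, quasi-projective, and defined over $\Qbar$ unless stated otherwise. Finite sets of places contain the archimedean ones. By Riemann's existence theorem, we identify finite quotients of $\pi_1(X(\CC))$ with connected Galois \'etale covers of $X$ over $\Qbar$. We write line bundles additively, and identify a Cartier divisor with its line bundle.

\section{Split divisors}
\subsection{Review of integral sets}
The following properties are standard.

\begin{lemma}\label{lem:integral}
Let $\Sigma\subset X(\Qbar)$ be an integral set.
\begin{enumerate}
\item If $Z\subset X$ is a closed subvariety, then $\Sigma\cap Z$ is an integral set in $Z$.
\item If $g$ is a regular function on $X$, then $g(\Sigma)\subset\OO_{K,S}$ for some $K$ and $S$.
\item If $\pi:Y\to X$ is finite \'etale, then $\pi^{-1}(\Sigma)$ is an integral set in $Y$.
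\item If $\mu:X'\to X$ is proper, and is an isomorphism over an open set $U$, then $\mu^{-1}(\Sigma\cap U)$ is an integral set in $X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
After enlarging $K$ and $S$, each of these morphisms extends to a morphism of models of the same type. This gives (1) and (2), and (4) follows from the valuative criterion of properness. In (3), the fibres over $\Sigma$ are finite \'etale $\OO_{K,S}$-schemes of fixed degree. By Hermite's theorem a single finite extension of $K$ splits them all. (This is the Chevalley--Weil theorem.)
\end{proof}

\subsection{Boundary components in covers}
Let $X$ be smooth of dimension $n$, and let $E$ be a boundary component of a good compactification $\overline{X}$.

\begin{lemma}\label{lem:components}
Let $Y\to X$ be the cover attached to a finite quotient $G$ of $\Gamma$, and let $\pi:\overline{Y}\to\overline{X}$ be the normalisation of $\overline{X}$ in $Y$. Then the number of connected components of $\pi^{-1}(E)$ is the index in $G$ of the image of $\Gamma_E$.
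\end{lemma}
\begin{proof}
We first show that the irreducible components of $\pi^{-1}(E)$ are disjoint. Any point of $E$ has a polydisc neighbourhood $U$ with coordinates $z_1,\ldots,z_n$ in which the boundary is $z_1\cdots z_k=0$ and $E$ is $z_1=0$. Let $U'$ be a connected component of $\pi^{-1}(U)$. As $U'$ is normal, $U'\cap Y$ is a connected finite cover of $U\cap X$. It is therefore dominated by a cover of the form $z_i=w_i^e$ for $i\leq k$, $z_i=w_i$ for $i>k$. The dominating map extends to a finite surjection from the $w$-polydisc onto $U'$. Hence $U'\cap\pi^{-1}(E)$ is the image of $\{w_1=0\}$, and is an irreducible analytic set. It follows that $U'$ meets only one irreducible component of $\pi^{-1}(E)$.

Every irreducible component of $\pi^{-1}(E)$ has dimension $n-1$, and so maps onto $E$. Thus the connected components of $\pi^{-1}(E)$ correspond to those of $\pi^{-1}(E^\circ)$. By the local description with $k=1$, $\pi^{-1}(T-E^\circ)$ is a punctured disc bundle over $\pi^{-1}(E^\circ)$, so the two have the same number of components. Finally, by covering space theory, the components of $\pi^{-1}(T-E^\circ)$ correspond to the cosets of the image of $\Gamma_E$ in $G$.
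\end{proof}

So $E$ is split exactly when its preimage can be made to have arbitrarily many connected components.

\subsection{Criteria for splitting}

\begin{lemma}\label{lem:orbit}
Let $\rho:\Gamma\to\GL_N(\CC)$ be a representation. Suppose some $\xi\in\CC^N$ has a finite orbit under $\Gamma_E$ and an infinite orbit under $\Gamma$. Then $E$ is split.
\end{lemma}
\begin{proof}
Let $m$ be the size of the $\Gamma_E$-orbit. Since $\Gamma$ is finitely generated, there is a finitely generated subring $A\subset\CC$ with $\rho(\Gamma)\subset\GL_N(A)$ and $\xi\in A^N$. Choose $r$ distinct elements of $\Gamma\xi$. The ring $A$ is a Jacobson domain, so they remain distinct modulo some maximal ideal $\mathfrak{m}$, and $A/\mathfrak{m}$ is finite. Let $G$ and $G_E$ be the images of $\Gamma$ and $\Gamma_E$ in $\GL_N(A/\mathfrak{m})$, and let $\overline{\xi}$ be the reduction of $\xi$. Then
\[
r\leq\#(G\overline{\xi})\leq [G:G_E]\cdot\#(G_E\overline{\xi})\leq [G:G_E]\cdot m.
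\]
Since $r$ is arbitrary, these indices are unbounded.
\end{proof}

The space $T-E^\circ$ is an oriented punctured disc bundle over $E^\circ$, so $\gamma_E$ is central in $\Gamma_E$. This gives a supply of vectors $\xi$.

\begin{lemma}\label{lem:loop}
Let $\rho:\Gamma\to\GL_N(\CC)$ be a representation whose image has Zariski closure $G$. Then $E$ is split if either
\begin{enumerate}
\item $\rho(\gamma_E)$ does not centralise $G^\circ$, or
\item $\rho$ is semisimple and $\rho(\gamma_E)$ is not diagonalisable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ act on $N\times N$ matrices by conjugation. The matrix $\xi=\rho(\gamma_E)$ is fixed by $\Gamma_E$. If its $\Gamma$-orbit is finite, then it commutes with a finite index subgroup of $\rho(\Gamma)$, and hence with $G^\circ$. So case (1) follows from Lemma \ref{lem:orbit}.

In case (2), $G^\circ$ is reductive. The unipotent part $u$ of $\xi$ is a nontrivial element of $G^\circ$, and is a polynomial in $\xi$. If $\xi$ centralised $G^\circ$, then $u$ would lie in the centre of $G^\circ$, which consists of semisimple elements. Hence we are in case (1).
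\end{proof}

\section{Proof of Theorem \ref{thm:approx}}
\subsection{Review of the Subspace Theorem}\label{subsec:review}
Let $D$ be a Cartier divisor on a projective variety, both defined over a number field $K$. We write $\lambda_{D,v}$ for a Weil function of $D$ at the place $v$, normalised so that the sum over all $v$ is the absolute height $h_D$. We put
\[
m_S(x,D):=\sum_{v\in S}\lambda_{D,v}(x).
\]
This is unchanged if we enlarge $K$ and replace $S$ by the places above it. Up to bounded functions, $\lambda_{D,v}$ is additive in $D$, compatible with pullback, and non-negative for $D$ effective. If $D_1$ and $D_2$ are effective with disjoint supports, then $\min(\lambda_{D_1,v},\lambda_{D_2,v})$ is bounded. See \cite[Chapter 2]{BG}. The proximity to a closed subscheme is defined as the proximity to its preimage in the blow-up.

We use the Subspace Theorem of Schmidt and Schlickewei in the form given by Vojta.

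\begin{theorem}[\cite{Vojta}, see also \cite{Levin}]\label{thm:subspace}
Let $\mathcal{H}$ be a finite set of hyperplanes in $\PP^{M-1}$ over $\Qbar$. There is a finite union $R$ of hyperplanes, depending only on $\mathcal{H}$, such that for every number field $K$ over which the members of $\mathcal{H}$ are defined, and every finite set $S$ of places of $K$,
\[
\sum_{v\in S}\max_J\sum_{P\in J}\lambda_{P,v}(y)\leq (M+1)h(y)+O(1)\qquad\text{for all }y\in\PP^{M-1}(K)-R.
\]
Here $J$ ranges over the linearly independent subsets of $\mathcal{H}$.
\end{theorem}

\subsection{Estimating the number of conditions}
Let $V$ be a normal projective variety of dimension $n>0$, let $L$ be a very ample line bundle, and let $D$ be a nonzero effective Cartier divisor with connected support. Choose an integer $c\geq0$ such that $cL+D$ is globally generated. For a positive integer $t$, put
\[
r_0(t):=2nt(1+ct)^{n-1}\,\frac{(D\cdot L^{n-1})}{(L^n)}.
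\]

Now let $\pi:V'\to V$ be a finite Galois cover of degree $N$, possibly ramified, with $V'$ a normal variety. Put $H:=\pi^*L$, which is ample and globally generated. Decompose
\[
\pi^*D=B_1+\cdots+B_r
\]
according to the connected components of its support. The $B_i$ are disjoint effective Cartier divisors.

\begin{lemma}\label{lem:count}
If $r>r_0(t)$, then for all large $m$ and all $i$,
\[
h^0(V',mH-tmB_i)\geq\tfrac12\,h^0(V',mH).
\]
\end{lemma}
\begin{proof}
The fibres of $\pi$ are orbits of the Galois group. Hence distinct Galois orbits of components $B_i$ have disjoint closed images in $V$. Since $D$ is connected, there is only one orbit. Therefore
\begin{equation}\label{eqn:degree}
(B_i\cdot H^{n-1})=\frac{N}{r}(D\cdot L^{n-1}).
\end{equation}

Put $k=tm$. Filtering by the order of vanishing along $B_i$ gives
\[
h^0(V',mH)-h^0(V',mH-kB_i)\leq\sum_{a=0}^{k-1}h^0\bigl(B_i,(mH-aB_i)|_{B_i}\bigr).
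\]
As $B_i$ is disjoint from the other components, the line bundles $B_i$ and $\pi^*D$ have the same restriction to $B_i$. So on $B_i$, the difference of $(m+ck)H$ and $mH-aB_i$ is the pullback of
\[
a(cL+D)+c(k-a)L,
\]
which is globally generated. It therefore has a section vanishing at no associated point of $B_i$, and multiplication by this section is injective. Thus each term of the sum is at most $h^0(B_i,(1+ct)mH)$. By asymptotic Riemann--Roch and \eqref{eqn:degree}, the sum is at most
\[
tm\cdot\frac{((1+ct)m)^{n-1}}{(n-1)!}\cdot\frac{N}{r}(D\cdot L^{n-1})\,(1+o(1)).
\]
On the other hand,
\[
h^0(V',mH)=\frac{m^n}{n!}\,N(L^n)\,(1+o(1)).
\]
The degree $N$ cancels in the ratio of these two quantities, which tends to $r_0(t)/2r<1/2$.
\end{proof}

\begin{proposition}\label{prop:cover}
If $r>r_0(t)$, then there is a proper closed subset $Z'\subset V'$ such that, for every number field $K$ over which the data are defined and every finite set of places $S$,
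\[
m_S(y,\pi^*D)\leq\frac{4}{t}\,h_H(y)+O(1)\qquad\text{for all }y\in V'(K)-Z'.
\]
\end{proposition}
\begin{proof}
Fix $m$ as in Lemma \ref{lem:count}, large enough that $mH$ is very ample. Put $k=tm$ and $M=h^0(V',mH)$, and embed $V'$ in $\PP^{M-1}$ by the complete linear system of $mH$. For each $i$, choose a basis $s_{i1},\ldots,s_{iM}$ of $H^0(V',mH)$ extending a basis of $H^0(V',mH-kB_i)$. Let $P_{ij}$ be the hyperplane defined by $s_{ij}$.

Apply Theorem \ref{thm:subspace} to the set of all $P_{ij}$, and let $Z'$ be the intersection of $V'$ with $R\cup\bigcup P_{ij}$. This is a proper closed subset, since $V'$ lies in no hyperplane. We may enlarge $K$ so that the $B_i$ and the $s_{ij}$ are defined over it.

At least $M/2$ of the sections $s_{i1},\ldots,s_{iM}$ vanish on $kB_i$. Hence, for every $i$ and every $v\in S$,
\[
\frac{Mk}{2}\,\lambda_{B_i,v}(y)\leq\sum_{j=1}^M\lambda_{P_{ij},v}(y)+O(1).
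\]
Since the $B_i$ are disjoint, $\lambda_{\pi^*D,v}\leq\max_i\lambda_{B_i,v}+O(1)$. Summing over $S$ and applying Theorem \ref{thm:subspace}, we obtain
\[
\frac{Mtm}{2}\,m_S(y,\pi^*D)\leq (M+1)m\,h_H(y)+O(1)
\]
for $y\notin Z'$. The result follows, because $M+1\leq 2M$ and $h_H$ is bounded below.
\end{proof}

\subsection{Completion of the proof}
In case (1) of Theorem \ref{thm:approx}, take $V=\overline{X}$ and $D=W$. All ample heights are comparable, so we may assume $h=h_L$ with $L$ very ample. Fix $t\geq4/\epsilon$. By Lemma \ref{lem:components}, there is a Galois \'etale cover $Y\to X$ such that the preimage of $W$ in $V'=\overline{Y}$ has more than $r_0(t)$ connected components. Let $Z'$ be as in Proposition \ref{prop:cover}, and put $Z:=\pi(Z')\cap X$.

Let $\Sigma$ be an integral set. By Lemma \ref{lem:integral}, all points of $\pi^{-1}(\Sigma)$ are defined over a single finite extension $K'$ of $K$. Let $S'$ be the set of places of $K'$ above $S$. If $x\in\Sigma-Z$ and $\pi(y)=x$, then
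\[
m_S(x,W)=m_{S'}(y,\pi^*W)+O(1)\leq\epsilon\,h_H(y)+O(1)=\epsilon\,h_L(x)+O(1).
\]

In case (2), let $V$ be the normalisation of the blow-up of $X$ along $W$, and let $D$ be the preimage of $W$. The fibres of $V\to X$ are connected since $X$ is normal, so $D$ is connected. By hypothesis, there are Galois \'etale covers $Y\to X$ in which the preimage of $W$ has arbitrarily many connected components. The preimage of $D$ in the normal variety $V'=V\times_XY$ has at least as many. We now argue as above, noting that an ample height on $V$ is bounded by a multiple of $h$, up to $O(1)$, outside a proper closed subset. \qed

\section{Proof of Theorem \ref{thm:nondense} and Corollary \ref{cor:loops}}

\begin{proof}[Proof of Theorem \ref{thm:nondense}]
Let $E_1,\ldots,E_q$ be the split components, and let $g_1,\ldots,g_n$ be algebraically independent regular functions on $\overline{X}-D^{\spl}$. Choose $e>0$ such that $\divi(g_i)+e\sum_jE_j$ is effective for all $i$.

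The rational map $\psi=(1:g_1:\cdots:g_n)$ to $\PP^n$ is dominant and generically finite, so the pullback of $\OO(1)$ to the closure of its graph is big. Hence there are a dense open $U\subset X$ and a constant $C>0$ such that
\begin{equation}\label{eqn:big}
h(x)\leq C\,h(\psi(x))+O(1)\qquad\text{for all }x\in U(\Qbar).
\end{equation}
Put $\epsilon=1/(2Ceq)$. Let $Z$ be the union of $X-U$ and the closed sets which Theorem \ref{thm:approx} attaches to $E_1,\ldots,E_q$ and $\epsilon$.

Let $\Sigma$ be an integral set. By Lemma \ref{lem:integral}, we may choose $K$ and $S$ such that all the data are defined over $K$, $\Sigma\subset X(K)$, and $g_i(\Sigma)\subset\OO_{K,S}$ for all $i$. For $x\in\Sigma$, only the places in $S$ then contribute to $h(\psi(x))$. So for $x\in\Sigma-Z$ we have
\[
h(\psi(x))\leq e\sum_{j=1}^q m_S(x,E_j)+O(1)\leq eq\epsilon\,h(x)+O(1).
\]
With \eqref{eqn:big}, this gives $h(x)\leq\frac12h(x)+O(1)$. Thus $\Sigma-Z$ has bounded height, and is finite by Northcott's theorem.
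\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loops}]
We must show that every boundary component $E$ is split. In case (1) this is Lemma \ref{lem:loop}. In case (2), for every $r$ there is a finite quotient of $\Gamma$ in which $\gamma_E$ has at least $r$ conjugates. The image of $\Gamma_E$ centralises $\gamma_E$, and so has index at least $r$.
\end{proof}

\begin{remark}
It is not enough for each $\gamma_E$ to have infinite order. This holds for a toric compactification of $\mathbb{G}_m^n$, where integral points are dense. In that case $\Gamma_E=\Gamma$ for every $E$.
\end{remark}

\section{Proof of Theorem \ref{thm:finite}}
\subsection{Reduction to a statement about boundary components}
In case (2), we first replace $X$ by a connected finite \'etale cover on which $\VV/3\VV$ is constant. By Minkowski's lemma, the monodromy group is then torsion-free. The cover is quasi-affine, and a degeneration in the cover maps to a degeneration in $X$, so the hypotheses are preserved. By Lemma \ref{lem:integral}, it is enough to show that the cover is Mordellic.

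In either case, suppose $\Sigma$ is an infinite integral set. Let $Z$ be an irreducible component of its Zariski closure with $\dim Z>0$. Let $Z'\to Z$ be a projective resolution of singularities, and let $\overline{Z}'$ be a good compactification of $Z'$. By Lemma \ref{lem:integral}, $Z'$ has a Zariski dense integral set. Since $Z$ is quasi-affine, $Z'$ has $\dim Z$ algebraically independent regular functions. We will contradict Theorem \ref{thm:nondense} by showing that every boundary component $E$ of $\overline{Z}'$ is split. In the rest of this section, $\Gamma$ denotes $\pi_1(Z'(\CC))$.

Given $c\in E^\circ(\CC)$, choose a smooth locally closed curve $C\subset\overline{Z}'_{\CC}$ which meets $E$ transversally at $c$ and has $C-\{c\}\subset Z'_{\CC}$. The composite
\[
\phi_c:C-\{c\}\to Z'_{\CC}\to X_{\CC}
\]
is a degeneration. Indeed, $Z'\to X$ is proper, so an extension of $\phi_c$ over $c$ would lift to $Z'_{\CC}$, whereas $c$ lies on the boundary. The loop around $c$ in $C$ represents $\gamma_E$.

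\subsection{Proof of Theorem \ref{thm:finite} part (1): semisimple local systems}
By a theorem of Mochizuki \cite[Theorem 25.30]{Moc}, the pullback of a semisimple local system along a morphism of smooth quasi-projective complex varieties is semisimple. So the given local system defines a semisimple representation $\rho$ of $\Gamma$. Applying the hypothesis to $\phi_c$ shows that $\rho(\gamma_E)$ is not diagonalisable. By Lemma \ref{lem:loop}, $E$ is split. \qed

\subsection{Proof of Theorem \ref{thm:finite} part (2): variations of Hodge structure}
We use the following properties of a polarisable integral variation of Hodge structure on a smooth quasi-projective variety. They are due to Borel, Deligne, Griffiths and Schmid, and can all be found in \cite[\S\S 4 and 7]{Schmid}.
\begin{enumerate}
\item[(a)] The monodromy representation is semisimple, and the monodromy around a boundary component is quasi-unipotent.
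\item[(b)] The variation extends across any smooth divisor around which it has trivial monodromy.
\item[(c)] A global flat section which is of type $(p,p)$ at one point is of type $(p,p)$ everywhere.
\end{enumerate}

Let $\rho$ be the monodromy representation of the pullback of $\VV$ to $Z'$. If $\rho(\gamma_E)$ has infinite order, then it is not diagonalisable by (a), and $E$ is split by Lemma \ref{lem:loop}. Otherwise $\rho(\gamma_E)=1$, since the monodromy group is torsion-free. By (b), the variation then extends to the open subvariety $Z^+:=Z'\cup E^\circ$ of $\overline{Z}'$. In particular, $\Gamma$ acts through its quotient $\pi_1(Z^+)$, and $\Gamma_E$ acts through $\pi_1(E^\circ)$.

On the universal cover of $E^\circ$, the locus where a given flat rational tensor is Hodge is analytic, and there are countably many such tensors. So we can choose $c\in E^\circ(\CC)$ such that every Hodge tensor at $c$ remains Hodge under parallel transport along every path in $E^\circ$. Since $\VV$ detects degenerations, there is a Hodge tensor $\xi$ at $c$ whose flat continuation is not Hodge on any neighbourhood of $c$ in $C$. We may assume $\xi$ is integral.

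The $\pi_1(E^\circ,c)$-orbit of $\xi$ consists of integral Hodge tensors at $c$, all of the same norm for the polarisation. The polarisation is definite on Hodge tensors, so this orbit is finite. Suppose the $\Gamma$-orbit of $\xi$ were also finite. Then $\xi$ would extend to a flat section on a connected finite \'etale cover of $Z^+$. By (c) this section would be Hodge everywhere, contrary to the choice of $\xi$. So the $\Gamma$-orbit is infinite, and $E$ is split by Lemma \ref{lem:orbit}. \qed

\begin{proof}[Proof of Corollary \ref{cor:proper}]
Suppose $\phi$ is a degeneration with trivial monodromy around $c$. By (b), its composite with the period map extends continuously over $c$. As the period map is proper, $\phi$ sends a punctured neighbourhood of $c$ into a compact subset of $X(\CC)$. Then the extension of $\phi$ to a projective closure of $X$ sends $c$ into $X$, a contradiction. So there are no such degenerations, and part (2) of Theorem \ref{thm:finite} applies.
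\end{proof}

\section{Families and examples}
\subsection{Periods on Milnor fibres}
To prove Corollary \ref{cor:families}, we need to know that a volume form has a nonzero period on every Milnor fibre, however special the smoothing. This is a consequence of the classical theory of the Brieskorn module.

\begin{lemma}\label{lem:milnor}
Let $d\geq1$, and let $F(x,t)$ and $u(x,t)$ be holomorphic near the origin of $\CC^{d+1}\times\CC$, with $F(0,0)=0$ and $u(0,0)\neq0$. Suppose that $F(x,0)$ has an isolated critical point at $0$, and that $F(x,t)=0$ is smooth near $x=0$ for small $t\neq0$. Then for all small $t\neq0$, the residue of $u\,dx/F$ has nonzero class in the $d$th cohomology group of the Milnor fibre $\{F(x,t)=0,\ |x|<\delta\}$.
\end{lemma}
\begin{proof}
Consider the map $\Phi=(F,t)$ to $\CC^2$, with coordinates $(s,t)$ on the target. Let $\Omega^p$ denote the germs at the origin of holomorphic $p$-forms in $x$ depending on $t$, and put
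\[
H'':=\Omega^{d+1}/\bigl(d_xF\wedge d_x\Omega^{d-1}\bigr).
\]
By a theorem of Brieskorn, Sebastiani and Greuel (see \cite{Greuel} or \cite[Chapter 8]{Loo}), $H''$ is a free $\CC\{s,t\}$-module of finite rank. It is the stalk of a vector bundle near $0\in\CC^2$, and at a point off the discriminant of $\Phi$, the residue map identifies the fibre of this bundle with $H^d$ of the Milnor fibre.

Since $d_xF$ vanishes at the origin, $g\,dx\mapsto g(0,0)$ is a well-defined linear form on $H''$. It vanishes on $sH''+tH''$, but not on $u\,dx$. Hence $u\,dx$ is part of a basis of $H''$, and is nonzero in every fibre near $0$. The fibres at the points $(0,t)$ give the lemma.
\end{proof}

\subsection{Proof of Corollary \ref{cor:families}}
Let $\VV$ be the restriction to $X$ of $R^df_*\Z$, modulo torsion. By Theorem \ref{thm:finite}, it is enough to show that $\VV$ detects degenerations.

A degeneration in $X$ extends to $B$. Restricting to a small disc $\Delta$ centred at $c=0$, we get a family $f:\mathcal{Y}_\Delta\to\Delta$ whose only singular fibre is $Y_0$. We take $\Delta$ small enough that $H^d(\mathcal{Y}_\Delta,\Q)=H^d(Y_0,\Q)$. Suppose the monodromy is trivial, so that $\VV$ extends over $\Delta$. Let $I\subset\VV_\Q$ be the constant local subsystem formed by the images of
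\[
H^d(\mathcal{Y}_\Delta,\Q)\to H^d(Y_t,\Q).
\]
The specialisation map from $H^d(Y_0,\Q)$ to the limit is a morphism of mixed Hodge structures \cite[Chapter 11]{PS}. So $I$ is a Hodge substructure at $0$, and, by polarisability, it is the image of an idempotent $\xi$ which is a Hodge tensor at $0$.

Suppose $\xi$ is Hodge in a neighbourhood of $0$. Then $I$ is a Hodge substructure of $H^d(Y_t,\Q)$ for all small $t\neq0$. Since the fibres are Du Bois, the map $H^d(Y_0,\CC)\to H^d(Y_0,\OO)$ is surjective, and $R^df_*\OO$ is locally free and commutes with base change \cite[\S4]{DB}. Hence $I_{\CC}\to H^d(Y_t,\OO)$ is surjective for small $t\neq0$. Being a Hodge substructure, $I$ then contains $H^{0,d}(Y_t)$, and so by conjugation
\begin{equation}\label{eqn:contains}
H^0(Y_t,\omega_{Y_t})\subset I_{\CC}.
\end{equation}

Let $y$ be a singular point of $Y_0$ at which $\omega_{Y_0}$ is globally generated. By Serre duality, $h^0(\omega_{Y_t})=h^d(\OO_{Y_t})$ is constant in $t$. So, after shrinking $\Delta$, there is a section $\eta$ of $\omega_{\mathcal{Y}_\Delta/\Delta}$ which does not vanish at $y$. Near $y$, the family is defined by one equation $F(x,t)=0$, and $\eta$ is the residue of $u\,dx/F$ with $u$ a unit. By Lemma \ref{lem:milnor}, the class of $\eta|_{Y_t}$ has nonzero restriction to the Milnor fibre at $y$.

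On the other hand, by \eqref{eqn:contains} this class extends to $\mathcal{Y}_\Delta$. The Milnor fibre lies in a contractible neighbourhood of $y$ in $\mathcal{Y}_\Delta$, so the restriction is zero. This contradiction shows that $\xi$ is not Hodge on any neighbourhood of $0$. \qed

\subsection{Complete intersections}\label{subsec:examples}
Fix $d\geq2$, and degrees $e_1,\ldots,e_k\geq3$ with $\sum e_i>N:=d+k$. Let $\mathcal{P}$ be the product of the projective spaces of forms of degrees $e_1,\ldots,e_k$ on $\PP^N$. The tuples which do not define a smooth $d$-fold form a divisor in $\mathcal{P}$ of positive degree in each factor \cite{Benoist}, so its complement is affine. Every $d$-dimensional member has globally generated dualising sheaf $\OO(\sum e_i-N-1)$.

Corollary \ref{cor:families} therefore applies to any smooth closed subvariety $B\subset\mathcal{P}$ whose members all have dimension $d$ and at worst isolated Du Bois hypersurface singularities. For every $K$ and $S$, only finitely many points of $B(K)$ have smooth reduction at all primes outside $S$.

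For example, the members with a singularity other than $A_1$ or $A_2$ have codimension at least three in $\mathcal{P}$, as one sees by counting conditions on $3$-jets. So $B$ may be a general surface cut out by very ample divisors. Allowing further singularities, such as all those of type ADE, gives bases of higher dimension. In no case does one need to know the monodromy of $B$ or of any of its subvarieties.

\begin{thebibliography}{CDY22}

\bibitem[Aut11]{Aut} P. Autissier. Sur la non-densit\'e des points entiers. \textit{Duke Math. J.} 158, 2011.

\bibitem[Ben12]{Benoist} O. Benoist. Degr\'es d'homog\'en\'eit\'e de l'ensemble des intersections compl\`etes singuli\`eres. \textit{Ann. Inst. Fourier} 62, 2012.

\bibitem[BG06]{BG} E. Bombieri and W. Gubler. \textit{Heights in Diophantine geometry}. Cambridge University Press, 2006.

\bibitem[BM24]{BM} Y. Brunebarbe and M. Maculan. Counting integral points of bounded height on varieties with large fundamental group. \textit{J. Reine Angew. Math.}, 2024.

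\bibitem[CDY22]{CDY} B. Cadorel, Y. Deng and K. Yamanoi. Hyperbolicity and fundamental groups of complex quasi-projective varieties. arXiv:2212.12225.

\bibitem[CZ02]{CZ02} P. Corvaja and U. Zannier. A subspace theorem approach to integral points on curves. \textit{C. R. Math. Acad. Sci. Paris} 334, 2002.

\bibitem[CZ04]{CZ04} P. Corvaja and U. Zannier. On integral points on surfaces. \textit{Ann. of Math.} 160, 2004.

\bibitem[DB81]{DB} P. Du Bois. Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere. \textit{Bull. Soc. Math. France} 109, 1981.

\bibitem[ELV23]{ELV} J. Ellenberg, B. Lawrence and A. Venkatesh. Sparsity of integral points on moduli spaces of varieties. \textit{Int. Math. Res. Not.}, 2023.

\bibitem[Fal91]{Fal91} G. Faltings. Diophantine approximation on abelian varieties. \textit{Ann. of Math.} 133, 1991.

\bibitem[Fal02]{Fal02} G. Faltings. A new application of Diophantine approximations. In \textit{A panorama of number theory or the view from Baker's garden}. Cambridge University Press, 2002.

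\bibitem[Gre75]{Greuel} G.-M. Greuel. Der Gau\ss-Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten. \textit{Math. Ann.} 214, 1975.

\bibitem[JL17]{JLo} A. Javanpeykar and D. Loughran. Complete intersections: moduli, Torelli, and good reduction. \textit{Math. Ann.} 368, 2017.

\bibitem[JL24]{JLi} A. Javanpeykar and D. Litt. Integral points on algebraic subvarieties of period domains: from number fields to finitely generated fields. \textit{Manuscripta Math.} 173, 2024.

\bibitem[KM23]{KM} T. Kr\"amer and M. Maculan. Arithmetic finiteness of very irregular varieties. Preprint, 2023.

\bibitem[Lev09]{Levin} A. Levin. Generalizations of Siegel's and Picard's theorems. \textit{Ann. of Math.} 170, 2009.

\bibitem[Loo84]{Loo} E. Looijenga. \textit{Isolated singular points on complete intersections}. Cambridge University Press, 1984.

\bibitem[LS20]{LS} B. Lawrence and W. Sawin. The Shafarevich conjecture for hypersurfaces in abelian varieties. arXiv:2004.09046.

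\bibitem[LV20]{LV} B. Lawrence and A. Venkatesh. Diophantine problems and $p$-adic period mappings. \textit{Invent. Math.} 221, 2020.

\bibitem[Moc07]{Moc} T. Mochizuki. Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, II. \textit{Mem. Amer. Math. Soc.} 185, 2007.

\bibitem[MR15]{MR} D. McKinnon and M. Roth. Seshadri constants, diophantine approximation, and Roth's theorem for arbitrary varieties. \textit{Invent. Math.} 200, 2015.

\bibitem[PS08]{PS} C. Peters and J. Steenbrink. \textit{Mixed Hodge structures}. Springer, 2008.

\bibitem[RV20]{RV} M. Ru and P. Vojta. A birational Nevanlinna constant and its consequences. \textit{Amer. J. Math.} 142, 2020.

\bibitem[Sch73]{Schmid} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. \textit{Invent. Math.} 22, 1973.

\bibitem[Voj89]{Vojta} P. Vojta. A refinement of Schmidt's subspace theorem. \textit{Amer. J. Math.} 111, 1989.

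\bibitem[Zan05]{Zan} U. Zannier. On the integral points on the complement of ramification-divisors. \textit{J. Inst. Math. Jussieu} 4, 2005.

\bibitem[Zuo00]{Zuo} K. Zuo. On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications. \textit{Asian J. Math.} 4, 2000.

\end{thebibliography}
\end{document}
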